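\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Prob}{\operatorname{Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
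\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Hyperbolic lattices and their ME classes]{Hyperbolic lattices compressed to the middle dimension and their measure equivalence classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dickmann--Hoganson--Kwak push a surface properly onto a graph by cutting it into pieces on which a top-degree obstruction vanishes. We carry out an analogous measured construction in hyperbolic $n$-space. We show that a lattice can be pushed down to dimension $n/2$, with rational coefficients and away from a set of arbitrarily small density. It follows that lattices in $\Isom(\HH^n)$ and $\Isom(\HH^m)$ are measure equivalent only when $n=m$. This settles the odd-dimensional case, left open by Gaboriau's work on $\ell^2$-Betti numbers. It also follows that the $\ell^2$-Betti numbers of every discrete subgroup of $\Isom(\HH^n)$ vanish above degree $n/2$.
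\end{abstract}

\maketitle

\section{Introduction}

Throughout, a \emph{hyperbolic lattice of dimension $n$} is a discrete subgroup of finite covolume in $\Isom(\HH^n)$, where $n\ge2$. Two countable groups are \emph{measure equivalent} (ME) if they have commuting free measure-preserving actions on a measure space, each with a fundamental domain of finite positive measure. Hyperbolic lattices of the same dimension are ME, and the basic question is whether the converse holds. Gaboriau \cite{Gab02} proved that ME groups have proportional $\ell^2$-Betti numbers, which answers the question when one of the two dimensions is even. In odd dimensions all of these numbers vanish, and the question has remained open; see \cite[Section 2.3]{Gab05}. We answer it.

\begin{theorem}\label{thm:ME}
Two hyperbolic lattices are measure equivalent if and only if they have the same dimension.
\end{theorem}

The invariant we use records how far a group can be pushed toward a low-dimensional spine. Informally, a group is \textbf{compressible in degree $k$} if there is an invariant random homotopy that removes all but a small proportion of the $k$-cells of its classifying space. See Definition~\ref{def:compress}. Compressibility in degree $k$ is an ME invariant, and it is obstructed by the $k$th $\ell^2$-Betti number $\beta_k$ of any subgroup. Our main work is to show that for hyperbolic lattices there is no other obstruction.

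\begin{theorem}\label{thm:compress}
Every discrete subgroup of $\Isom(\HH^n)$ is compressible in every degree $k>n/2$.
\end{theorem}

The proof has a parallel in the work of Dickmann--Hoganson--Kwak \cite{DHK}, who characterize the surfaces that are properly homotopy equivalent to graphs. They observe that the top compactly supported cohomology of the whole surface may vanish while an obstruction survives in the pieces left after cutting. When it does not survive, they cut the surface suitably and retract one piece at a time. Our argument is similar in outline, though it uses none of their theorems. An odd-dimensional hyperbolic manifold has no $\ell^2$-homology, but the pieces left after cutting it may have some. We cut only along totally geodesic hypersurfaces, which keeps the $\ell^2$-homology of the pieces in degrees at most $n/2$. We then push the pieces down one dimension at a time.

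\textbf{Kleinian groups.} Davis--Okun \cite{DO} conjectured that a group acting properly on a contractible $n$-manifold has $\beta_k=0$ for $k>n/2$. Theorem~\ref{thm:compress} proves this for isometric actions on $\HH^n$, with no assumption of finite generation or geometric finiteness.

\begin{corollary}\label{cor:betti}
If $\Lambda<\Isom(\HH^n)$ is discrete, then $\beta_k(\Lambda)=0$ for all $k>n/2$.
\end{corollary}

For instance, suppose a closed hyperbolic $(2m+1)$-manifold fibers over the circle. By Poincar\'e duality the fiber then satisfies the Singer conjecture: its $\ell^2$-Betti numbers vanish outside degree $m$.

\textbf{Ergodic dimension.} Compressibility is a rational homological variant of Gaboriau's approximate ergodic dimension. Using ergodic dimension, he showed that if lattices of dimensions $2p+1\le 2r+1$ are ME, then $r\le 2p$ \cite[Corollary 6.9]{Gab02}. The top-degree argument of \cite{GN} lowers this to $r\le 2p-1$. Both estimates rest on the upper bound $n-1$ for the ergodic dimension of a lattice of dimension $n$. Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT} extended that bound to all compact aspherical manifolds. To our knowledge, dimensions $5$ and $7$ had not been separated. For \emph{integrable} measure equivalence, a much stronger rigidity theorem is due to Bader--Furman--Sauer \cite{BFS}. We assume no integrability.

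Our homotopies have rational coefficients, so they do not determine the ergodic dimension itself.

\begin{question}
Is the ergodic dimension of a hyperbolic lattice of dimension $n$ equal to $\lceil n/2\rceil$?
\end{question}

Combined with the invariants surveyed in \cite[Section 2.3]{Gab05}, Theorem~\ref{thm:ME} classifies lattices in rank one simple Lie groups up to ME, apart from the following case. Gaboriau expects a negative answer.

\begin{question}
For $m\ge2$, can a lattice in $\mathrm{SO}(2m,1)$ be ME to a lattice in $\mathrm{SU}(m,1)$?
\end{question}

\textbf{Virtual fibering.} Several of our tools have their origin in work on fibering and on the Singer conjecture. The cutting argument of Lemma~\ref{lem:chambers} follows Davis--Okun \cite{DO} and Okun--Schreve \cite{OS}. Lemma~\ref{lem:tower} is a form of Agol's RFRS tower \cite{Agol}. Kielak \cite{Kielak} discovered that such towers turn $\ell^2$-vanishing into statements about finite chains, and Fisher \cite{Fisher} used this to lower cohomological dimension by one. Their theorems do not provide totally geodesic cuts, which we need in order to repeat the step. We therefore prove a substitute, Proposition~\ref{prop:truncate}. Its proof uses an induction in the spirit of the complexity arguments of \cite{DHS,JL}.

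\textbf{Outline.} Section~\ref{sec:prelim} collects the results we quote. In Section~\ref{sec:obstruction} we define compressibility and show that $\ell^2$-Betti numbers obstruct it. In Section~\ref{sec:construction} we compress one arithmetic lattice in each dimension. In Section~\ref{sec:ME} we transfer compressibility to other groups and prove the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{\texorpdfstring{$\ell^2$}{l2}-Betti numbers}
Our general reference is \cite{Luck}. Let a countable group $\Lambda$ act freely on a contractible CW complex $Y$. By Cheeger--Gromov \cite{CG},
\begin{equation}\label{eq:CG}
\beta_k(\Lambda)=\sup_{Y_0}\ \inf_{Y_1\supset Y_0}\ \dim_\Lambda\overline{\operatorname{im}}\bigl(\bar H_k^{(2)}(Y_0)\to\bar H_k^{(2)}(Y_1)\bigr).
\end{equation}
Here $Y_0$ and $Y_1$ range over cocompact invariant subcomplexes, and $\bar H^{(2)}_k$ is reduced $\ell^2$-homology.

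\begin{fact}[\cite{Dodziuk,Gab02}]\label{fact:betti}
ME groups have proportional $\ell^2$-Betti numbers. A hyperbolic lattice of dimension $n$ has $\beta_k\ne0$ if and only if $k=n/2$.
\end{fact}

\subsection{The Linnell division ring}
The next fact applies to subgroups of right-angled Artin groups, since these are locally indicable.

\begin{fact}[{\cite{JL}; see also \cite[Chapter 10]{Luck}}]\label{fact:linnell}
Let $\G$ be a countable locally indicable group. Then $\Q\G$ lies in a division ring with the following properties, where $\D(N)$ denotes the division subring generated by a subgroup $N\le\G$.
\begin{enumerate}
\item If $\Lambda\le N\le\G$, then $\dim_{\D(N)}H_k(\Lambda;\D(N))=\beta_k(\Lambda)$.
\item If $N'\trianglelefteq N\le \G$ and $N/N'$ is infinite cyclic, generated by the image of $t$, then the powers of $t$ are linearly independent over $\D(N')$.
\end{enumerate}
\end{fact}

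In the situation of (2), $\D(N)$ is the Ore division ring of the skew polynomial ring $\D(N')[t^{\pm1}]$. It therefore embeds in the skew Laurent series ring $\D(N')(\!(t)\!)$. We write $x=\sum_{i\ge i_0}x_it^i$ and call $x_0$ the \textbf{constant term} of $x$. Taking the constant term is a map of $\D(N')$-bimodules that fixes the elements of $N'$ and kills those of $N\setminus N'$.

\subsection{Hyperplane arrangements}\label{ssec:arr}
A \textbf{chamber} of a locally finite family of hyperplanes in $\HH^n$ is a component of the complement of their union. Chambers are convex.

Let $A$ be a right-angled Artin group. For a standard generator $s$, let $A_s$ be the subgroup generated by the other standard generators that commute with $s$. A \textbf{wall of type $s$} is a set of edges $\{(x,xs):x\in uA_s\}$ in the Cayley graph of $A$. Its \emph{negative side} is $uA_s$, its \emph{positive side} is $usA_s$, and its \emph{carrier} is the union of the two sides. Each wall separates the Cayley graph into two components, and a geodesic crosses each wall at most once.

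\begin{fact}[\cite{BHW,HW12,HW08}]\label{fact:special}
For each $n\ge2$ there exist a torsion-free cocompact lattice $\G<\Isom(\HH^n)$, a locally finite $\G$-invariant family $\cP$ of co-oriented hyperplanes, and an embedding of $\G$ in a right-angled Artin group $A$, with the following properties.
\begin{enumerate}
\item Distinct hyperplanes in the same $\G$-orbit are disjoint.
\item There are $\G$-equivariant maps from the chambers of $\cP$ to $A$, and from $\cP$ to the walls of $A$. Two chambers adjacent along $P$ are sent to the endpoints of an edge of the wall assigned to $P$.
\end{enumerate}
\end{fact}

To extract this statement, take a cocompact arithmetic lattice of simplest type. By \cite{BHW,HW12}, it acts properly and cocompactly on the cube complex dual to a locally finite family of hyperplanes, and the quotient by some torsion-free subgroup $\G$ of finite index is special. Hyperplanes of a special complex are two-sided and embedded, which gives the co-orientations and (1). The local isometry to a Salvetti complex from \cite{HW08} gives the embedding and (2).

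A subfamily $\cH\subset\cP$ is \textbf{periodic} if it is invariant under a finite-index subgroup $\Delta\le\G$. Let $P_1,\dots,P_q$ represent the $\G$-orbits in $\cP$, and let $\gamma\Delta$ be a uniformly random coset. The \textbf{density} of $\cH$ is
\[
\dens(\cH)=\sum_{i=1}^q\Prob(P_i\in\gamma\cH).
\]
Density does not depend on $\Delta$, is additive on disjoint unions, and is at most $q$. Every $P\in\cP$ satisfies $\Prob(P\in\gamma\cH)\le\dens(\cH)$.

Now let $\cW\subset\cP$ be a single $\Delta$-orbit. Its members are disjoint, so there is a \textbf{height function} $\Phi_\cW\colon\HH^n\to\Z$ that is constant on chambers of $\cW$ and increases by one across each hyperplane of $\cW$. On a hyperplane we give it the value taken just on the negative side. There is then a homomorphism $\phi_\cW\colon\Delta\to\Z$ with
\[
\Phi_\cW(\gamma x)=\Phi_\cW(x)+\phi_\cW(\gamma).
\]

\section{Groups that are not compressible}\label{sec:obstruction}

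For a countable group $\Lambda$, let $S_k(\Lambda)$ be the rational vector space with basis $\Lambda^{k+1}$, with the usual boundary map. We call the basis elements \emph{simplices}. This is the chain complex of a contractible complex $Y$ on which $\Lambda$ acts freely. An \emph{invariant random linear map} $H\colon S_{k-1}(\Lambda)\to S_k(\Lambda)$ is a random linear map whose law is invariant under $H\mapsto\lambda H\lambda^{-1}$ for all $\lambda\in\Lambda$.

\begin{definition}\label{def:compress}
Let $k\ge1$. The group $\Lambda$ is \textbf{compressible in degree $k$} if for every finite set $F$ of $k$-simplices and every $\eps>0$, there is an invariant random linear map $H\colon S_{k-1}(\Lambda)\to S_k(\Lambda)$ with
\[
\Prob(\partial H\partial\sigma=\partial\sigma)\ge1-\eps\qquad\text{for each }\sigma\in F.
\]
\end{definition}

The equation says that $\sigma-H\partial\sigma$ is a cycle, and hence a boundary. In other words, $H$ is part of a chain homotopy that sends $\sigma$ to zero.

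\begin{example}
The group $\Z$ is compressible in degree $1$. Cut $\Z$ into intervals of length $d$ with a uniformly random offset. Let $H(x)=(x',x)$, where $x'$ is the first point of the interval containing $x$. Then $\partial H\partial(x,y)=\partial(x,y)$ whenever $x$ and $y$ lie in the same interval.
\end{example}

\begin{proposition}\label{prop:obstruction}
If $\beta_k(\Lambda)\neq0$, then $\Lambda$ is not compressible in degree $k$.
\end{proposition}

\begin{proof}
Suppose $\Lambda$ is compressible in degree $k$. Fix $\eps>0$ and a cocompact invariant subcomplex $Y_0\subset Y$. Let $F$ represent the orbits of its $k$-simplices, and take $H$ as in Definition~\ref{def:compress}.

Given a finite set $T$ of chains, say that a chain $c$ is \emph{near} the simplex $(\lambda_0,\lambda_1,\dots)$ if $\lambda_0^{-1}c\in T$. Call a $k$-simplex $\sigma$ of $Y_0$ \emph{good} if
\begin{itemize}
\item $H\tau$ is near $\tau$ for each $(k-1)$-face $\tau$ of $\sigma$, and
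\item $\sigma-H\partial\sigma=\partial y_\sigma$ for some chain $y_\sigma$ near $\sigma$.
\end{itemize}
There are only countably many rational chains, so we can choose $T$ so that each $\sigma$ is good with probability at least $1-2\eps$. Let $Y_1$ be a cocompact invariant subcomplex containing $Y_0$ and the chains in $T$.

A linear map that sends each simplex of $Y_0$ either to zero or to a chain near it is bounded on $\ell^2$. So if $z=\sum z_\sigma\sigma$ is an $\ell^2$-cycle supported on good simplices, we may sum the equations above and obtain $z=\partial\sum z_\sigma y_\sigma$. Thus $z$ vanishes in $\bar H_k^{(2)}(Y_1)$.

Inside the space of $\ell^2$-cycles of $Y_0$, let $V$ be the orthogonal complement of those that vanish in $\bar H^{(2)}_k(Y_1)$. Then $\dim_\Lambda V$ is the dimension appearing in \eqref{eq:CG}. Let $\Pi$ be the orthogonal projection onto $V$, and let $\chi$ be the coordinate projection onto the simplices that are not good. We have shown that $\chi$ is injective on $V$. Hence the partial isometry $J$ in the polar decomposition of $\chi\Pi$ satisfies $J^*J=\Pi$ and $JJ^*\le\chi$. Since the law of $J$ is invariant,
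\[
\dim_\Lambda V=\sum_{\sigma\in F}\mathbb E\|J\sigma\|^2
=\sum_{\sigma,\tau\in F}\sum_{\lambda\in\Lambda}\mathbb E|\langle J\sigma,\lambda\tau\rangle|^2
=\sum_{\tau\in F}\mathbb E\|J^*\tau\|^2\le2\eps|F|.
\]
As $\eps$ was arbitrary, \eqref{eq:CG} gives $\beta_k(\Lambda)=0$.
\end{proof}

\section{Lattices that are compressible}\label{sec:construction}

Fix $\G$, $\cP$ and $A$ as in Fact~\ref{fact:special}. This section proves the following.

\begin{proposition}\label{prop:lattice}
The lattice $\G$ is compressible in every degree $k>n/2$.
\end{proposition}

We will repeat three steps, starting from dimension $d=n$ and continuing while $d>n/2$.
\begin{enumerate}
\item Check that the pieces cut out so far have no $\ell^2$-homology in degree $d$.
\item Use this to write a homotopy off the $d$-cells, with coefficients in the Linnell ring.
\item Make further cuts, of small density, after which the homotopy can be replaced on each piece by one made of finite chains.
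\end{enumerate}

\subsection{The homology of the pieces}

\begin{lemma}\label{lem:chambers}
Let $\Delta$ act freely, properly and cocompactly by isometries on $\HH^n$, where $n\ge0$. Let $\cW_1,\dots,\cW_r$ be locally finite $\Delta$-invariant families, each consisting of pairwise disjoint co-oriented hyperplanes. Then the stabilizer of any chamber of $\cW_1\cup\dots\cup\cW_r$ has $\beta_k=0$ for $k>n/2$.
\end{lemma}

\begin{proof}
We induct on $n$ and then on $r$. If $n\le1$, the stabilizers are trivial or infinite cyclic. If $r=0$, use Fact~\ref{fact:betti}.

Otherwise let $U$ be a chamber of $\cW_1\cup\dots\cup\cW_{r-1}$, with stabilizer $G$. The members of $\cW_r$ that meet $U$ cut it into chambers of the whole family. The group $G$ acts without inversions on the dual tree, and the vertex groups $G_v$ are the stabilizers we want to study.

An edge group $G_e$ is the stabilizer of $P\cap U$ for some $P\in\cW_r$. By local finiteness, $\Stab_\Delta(P)$ acts cocompactly on $P\cong\HH^{n-1}$. Moreover, $P\cap U$ is a chamber of the family that $\cW_1,\dots,\cW_{r-1}$ induce on $P$. So for $k>n/2$, induction gives $\beta_k(G_e)=0=\beta_k(G)$. With coefficients in the von Neumann algebra of $G$, the Mayer--Vietoris sequence
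\[
\bigoplus_eH_k(G_e)\longrightarrow\bigoplus_vH_k(G_v)\longrightarrow H_k(G)
\]
now shows that $\beta_k(G_v)=0$ for every $v$.
\end{proof}

\subsection{A tower of cuts}\label{ssec:tower}
Let $\Delta\le\G$ have finite index. Define finite-index subgroups by $\Delta^{(0)}=\Delta$ and
\[
\Delta^{(i+1)}=\{\gamma\in\Delta^{(i)}:\phi_\cW(\gamma)\text{ is even for every $\Delta^{(i)}$-orbit }\cW\subset\cP\}.
\]

\begin{lemma}\label{lem:tower}
For each $g\in\G\setminus\{1\}$, some $\Delta^{(i)}$ contains no conjugate of $g$.
\end{lemma}

\begin{proof}
We first record a parity property.
\begin{itemize}
\item[($*$)] If $\gamma\in\Delta^{(i+1)}$ and $u\in A$, then any edge path from $u$ to $\gamma u$ crosses each $\Delta^{(i)}$-orbit of walls an even number of times.
\end{itemize}
Indeed, the parity depends neither on the path nor on $u$. By Fact~\ref{fact:special}(2) we can compute it along a generic path in $\HH^n$, where it is a sum of numbers $\phi_\cW(\gamma)$ modulo $2$.

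We claim that distinct walls whose carriers are at distance less than $i$ lie in distinct $\Delta^{(i)}$-orbits. This is vacuous for $i=0$. Assume it for $i$, and suppose that $W'=\gamma W\ne W$, where $\gamma\in\Delta^{(i+1)}$ and the carriers are at distance $\ell\le i$. Let $s$ be the type of $W$, and let $w$ be a shortest path between the carriers. It crosses neither $W$ nor $W'$.

Extend $w$ by at most one edge of $W$ and at most one edge of $W'$, so that it runs from a vertex $u$ on the negative side of $W$ to the negative side of $W'$. Then continue to $\gamma u$ using generators of $A_s$. Call the resulting path $\hat w$.

If $\ell=0$, the common vertex is on the negative side of one wall and the positive side of the other. Then $\hat w$ has exactly one edge of type $s$, contradicting ($*$).

If $\ell>0$, let $W''$ be the wall containing the first edge of $w$. By minimality of $w$, the type of $W''$ is not a generator of $A_s$. So $\hat w$ crosses $W''$ exactly once. Any other wall of that type crossed by $\hat w$ has a vertex of $w$ in its carrier, and this vertex is within $\ell-1<i$ of the carrier of $W''$. By the inductive hypothesis, $\hat w$ crosses the $\Delta^{(i)}$-orbit of $W''$ exactly once. This again contradicts ($*$), and the claim follows.

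Finally, let $L\ge1$ be the word length of $g$ in $A$. Any conjugate of $g$ moves some vertex a distance $L$. A geodesic realizing this distance crosses $L$ distinct walls, and by the claim they lie in distinct $\Delta^{(L)}$-orbits. By ($*$), the conjugate is not in $\Delta^{(L+1)}$.
\end{proof}

Now fix $\eps>0$. List the $\Delta^{(0)}$-orbits in $\cP$, then the $\Delta^{(1)}$-orbits, and so on, as a single sequence $\cW_0,\cW_1,\dots$. Write $\Phi_j$ and $\phi_j$ for the height function and homomorphism of $\cW_j$. Choose positive even integers $d_j$ with $\sum_j q/d_j<\eps$. Set $\Delta_0=N_0=\Delta$ and
\[
\Delta_{j+1}=\{\gamma\in\Delta_j:\phi_j(\gamma)\in d_j\Z\},\qquad
N_{j+1}=\{\gamma\in N_j:\phi_j(\gamma)=0\}.
\]
Because the $d_j$ are even, $\Delta_j\le\Delta^{(i)}$ whenever $\cW_j$ is listed as a $\Delta^{(i)}$-orbit. So these definitions make sense. The group $N_j$ is the common kernel of $\phi_0,\dots,\phi_{j-1}$ on $\Delta_j$. In particular it is normal in $\Delta_j$, and $N_j/N_{j+1}$ is trivial or infinite cyclic.

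Sort the hyperplanes of $\cW_j$ by height modulo $d_j$. Each of the $d_j$ classes is $\Delta_{j+1}$-invariant, and we choose one, possibly empty, of density at most $q/d_j$. Let $\cA_j$ be the union of the classes chosen from $\cW_0,\dots,\cW_{j-1}$. The construction has the following properties.
\begin{enumerate}
\item[(T1)] The families $\cA_j$ increase, $\cA_j$ is $\Delta_j$-invariant, and $\dens(\cA_j)<\eps$.
\item[(T2)] The functions $\Phi_0,\dots,\Phi_{j-1}$ are bounded on the closure of each chamber $U$ of $\cA_j$. Hence $\Stab_{\Delta_j}(U)\le N_j$.
\item[(T3)] For each $g\ne1$ and all large $j$, the group $N_j$ contains no conjugate of $g$.
\end{enumerate}

\subsection{From the Linnell ring to finite chains}
We keep the notation of Section~\ref{ssec:tower}. Let $c_j\colon\D(N_j)\to\D(N_{j+1})$ be the constant term map for a chosen generator of $N_j/N_{j+1}$, or the identity if $N_{j+1}=N_j$. We regard elements of $\D(N_j)$ as having \emph{level} $j$. The \textbf{children} of such an element $x$ are the elements
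\[
c_j(uxv),\qquad\text{where }u,v\in\Delta_j\text{ and }uv\in N_j.
\]
They have level $j+1$. Note that $uxv=(uxu^{-1})(uv)$ lies in $\D(N_j)$ and has the same children as $x$.

A \emph{monomial} is a rational multiple of a group element, possibly zero. Children of monomials are monomials. Call $x$ \textbf{tame} if every infinite sequence of successive children starting at $x$ reaches a monomial. A tame element has an ordinal \textbf{rank}: monomials have rank $0$, and otherwise the rank is the least ordinal exceeding the ranks of all children. For $u,v$ as above, $x$ and $uxv$ have the same rank.

\begin{lemma}\label{lem:tame}
Every element of $\D(N_j)$ is tame.
\end{lemma}

\begin{proof}
For a finite set $F\subset\D(N_j)$ of nonzero tame elements, let $R(F)$ be the ring generated by $\Q N_j$, the elements of $F$, and their inverses. We show that $R(F)$ consists of tame elements. The tame elements then form a division subring containing $N_j$, which proves the lemma. We induct on the largest rank $\alpha$ occurring in $F$, for all levels at once.

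If $\alpha=0$, then $R(F)=\Q N_j$. A descendant at level $j'$ of an element $y\in\Q N_j$ is supported in $N_{j'}\cap u\supp(y)v$ for some $u,v\in\G$. If this set has two elements, then $N_{j'}$ contains a conjugate of $g'g^{-1}$ for distinct $g,g'\in\supp(y)$. By (T3) this cannot happen for large $j'$. So $y$ is tame.

Suppose $\alpha>0$. Let $R'$ be the ring generated by $\Q N_{j+1}$, the nonzero children of elements of $F$, and their inverses. These children have rank less than $\alpha$, and each element of $R'$ involves only finitely many of them. By induction $R'$ consists of tame elements. It therefore suffices to show that every child $c_j(uyv)$ of an element $y\in R(F)$ lies in $R'$. Since $uyv\in R(uFu^{-1})$, and $uFu^{-1}$ has the same children as $F$, we may assume $u=v=1$.

If $N_{j+1}=N_j$, then $R(F)\subset R'$ and we are done. Otherwise we expand in powers of $t\in N_j$. The ring $R'$ is invariant under conjugation by $t^{\pm1}$, because $tc_j(x)t^{-1}=c_j(txt^{-1})$. Hence $R'(\!(t)\!)$ is a subring of $\D(N_{j+1})(\!(t)\!)$, and it contains $\Q N_j$. It contains each $x\in F$, since the coefficients $x_i=c_j(xt^{-i})$ are children of $x$. It also contains $x^{-1}$, since the lowest nonzero coefficient of $x$ is a unit of $R'$. Thus $R(F)\subset R'(\!(t)\!)$, and $c_j(y)\in R'$.
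\end{proof}

We can now carry out the third step of the strategy.

\begin{proposition}\label{prop:truncate}
Let $\Delta\le\G$ have finite index, and let $\Sigma,\Sigma',\Sigma''$ be free $\Delta$-sets with finitely many orbits. Let $\pi\colon\Sigma\to\HH^n$ be equivariant. Let $a\colon\Q\Sigma\to\Q\Sigma'$ and $b\colon\Q\Sigma\to\Q\Sigma''$ be equivariant linear maps such that $b$ factors through $a$ after applying $\D(\Delta)\otimes_{\Q\Delta}-$.

Then for every $\eps>0$ there are a finite-index subgroup $\Delta'\le\Delta$, a $\Delta'$-invariant family $\cA\subset\cP$ of density less than $\eps$, and linear maps $B_U\colon\Q\Sigma'\to\Q\Sigma''$ indexed by the chambers $U$ of $\cA$, such that
\begin{enumerate}
\item $B_{\gamma U}=\gamma B_U\gamma^{-1}$ for all $\gamma\in\Delta'$, and
\item $B_U(a\sigma)=b\sigma$ whenever $\pi(\sigma)\in\overline U$.
\end{enumerate}
\end{proposition}

\begin{proof}
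Build the tower of Section~\ref{ssec:tower} for $\Delta$ and $\eps$. For a chamber $U$ of $\cA_j$, put $\Sigma_U=\pi^{-1}(\overline U)$. This set meets only finitely many $N_j$-orbits. Indeed, $\Sigma$ has finitely many $\Delta_j$-orbits, and by (T2) the condition $\gamma\sigma\in\Sigma_U$, for fixed $\sigma$, bounds $\phi_0(\gamma),\dots,\phi_{j-1}(\gamma)$.

Write $a\sigma=\sum a(\sigma,\tau')\tau'$ and $b\sigma=\sum b(\sigma,\tau'')\tau''$ with rational coefficients. A \emph{solution of level $j$ on $U$} is a function $B\colon\Sigma'\times\Sigma''\to\D(N_j)$ that is supported on finitely many $(N_j\times N_j)$-orbits and satisfies
\begin{align}
B(u\tau',v\tau'')&=uB(\tau',\tau'')v^{-1}&&(u,v\in N_j),\label{eq:equiv}\\
\sum_{\tau'\in\Sigma'}a(\sigma,\tau')B(\tau',\tau'')&=\sum_{u\in N_j}b(\sigma,u\tau'')\,u&&(\sigma\in\Sigma_U,\ \tau''\in\Sigma'').\label{eq:solve}
\end{align}
The matrix of the given factorization is a solution of level $0$ on $\HH^n$, which is the only chamber of $\cA_0=\varnothing$.

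By Lemma~\ref{lem:tame} and \eqref{eq:equiv}, the values of a solution are tame and have only finitely many ranks. Call the largest of these the rank of the solution. For $\gamma\in\Delta_j$, the function $(\gamma\tau',\gamma\tau'')\mapsto\gamma B(\tau',\tau'')\gamma^{-1}$ is a solution on $\gamma U$ of the same rank.

Let $B$ be a solution of level $j$ on $U$, and let $U'\subset U$ be a chamber of $\cA_{j+1}$. Let $T'\subset\Sigma'$ be the union of the $N_{j+1}$-orbits that meet $\supp(a\sigma)$ for some $\sigma\in\Sigma_{U'}$. Define $T''\subset\Sigma''$ in the same way using $b$. Both are finite unions of orbits. Put
\[
B^+=c_j\circ B\ \text{ on }T'\times T'',\qquad B^+=0\ \text{ elsewhere}.
\]
We check that $B^+$ is a solution of level $j+1$ on $U'$. Equation \eqref{eq:equiv} holds because $c_j$ is a bimodule map. For $\tau''\in T''$, we obtain \eqref{eq:solve} by applying $c_j$ to the equation for $B$. For $\tau''\notin T''$, both sides of \eqref{eq:solve} vanish. Each nonzero value of $B^+$ is a child of a value of $B$. So either $B^+$ has smaller rank than $B$, or both have rank $0$.

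In particular, every chamber of $\cA_j$ has a solution of level $j$. Take one of least rank on each chamber, and let $\rho_j$ be the largest of these ranks. The maximum exists because there are finitely many $\Delta_j$-orbits of chambers. We have shown that $\rho_{j+1}<\rho_j$ unless $\rho_j=0$. Hence $\rho_j=0$ for some $j$.

For this $j$, set $\Delta'=\Delta_j$ and $\cA=\cA_j$. A solution $B$ of rank $0$ on $U$ takes values in $\Q N_j$. It defines an $N_j$-equivariant linear map
\[
B_U(\tau')=\sum_{\tau''}B(\tau',\tau'')\,\tau'',
\]
where $\tau''$ runs over representatives of the $N_j$-orbits in $\Sigma''$. Equation \eqref{eq:solve} gives (2). By (T2), the map $B_U$ is equivariant under $\Stab_{\Delta'}(U)$. We may therefore choose $B_U$ for one chamber in each $\Delta'$-orbit and define the others by (1).
\end{proof}

\subsection{Pushing the pieces down}
Subdivide a Dirichlet tiling for $\G$ along $\cP$. This gives an invariant cell structure on $\HH^n$ in which the closure of any chamber of any subfamily of $\cP$ is a subcomplex. For periodic $\cH\subset\cP$, let
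\[
C_*(\cH)=\bigoplus_{U}C_*(\overline U;\Q),
\]
where $U$ runs over the chambers of $\cH$. This is the chain complex of $\HH^n$ cut open along $\cH$. If $\cH\subset\cH'$, the inclusions of chambers give a chain map $\iota\colon C_*(\cH')\to C_*(\cH)$.

\begin{proposition}\label{prop:push}
Let $\lfloor n/2\rfloor\le d\le n$ and $\eps>0$. There are a finite-index subgroup $\Delta\le\G$, a $\Delta$-invariant family $\cH\subset\cP$ of density less than $\eps$, and a $\Delta$-equivariant chain map
\[
f\colon C_*(\cH)\to C_*(\HH^n;\Q)
\]
that preserves the augmentation and vanishes in degrees greater than $d$.
\end{proposition}

\begin{proof}
For $d=n$, take $\cH=\varnothing$ and let $f$ be the identity. Now suppose that $d>n/2$ and that $\Delta,\cH,f$ satisfy the statement for $d$ and $\eps/2$. We prove it for $d-1$ and $\eps$.

Closed chambers are contractible, so Lemma~\ref{lem:chambers} and Fact~\ref{fact:linnell}(1) give
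\[
H_d\bigl(\D(\Delta)\otimes_{\Q\Delta}C_*(\cH)\bigr)=\bigoplus_U H_d\bigl(\Stab_\Delta(U);\D(\Delta)\bigr)=0,
\]
where $U$ runs over orbit representatives. Also $f_d\partial_{d+1}=\partial_{d+1}f_{d+1}=0$. Over the division ring $\D(\Delta)$ we thus have
\[
\ker\partial_d=\operatorname{im}\partial_{d+1}\subset\ker f_d,
\]
so $f_d$ factors through $\partial_d$.

Apply Proposition~\ref{prop:truncate} with $a=\partial_d$, $b=f_d$ and $\eps/2$, where $\pi$ chooses a point of each $d$-cell equivariantly. We obtain $\Delta'$, $\cA$ and maps $B_U$. Let $\cH'=\cH\cup\cA$, which has density less than $\eps$. Each chamber $U'$ of $\cH'$ lies in a unique chamber $U$ of $\cA$. Define $h=B_U\circ\iota$ on $C_{d-1}(\overline{U'};\Q)$, and let $h=0$ in all other degrees.

The map $h$ is $\Delta'$-equivariant, and $h\partial\sigma=f_d\iota\sigma$ for every $d$-cell $\sigma$ of $C_*(\cH')$. Therefore the chain map $f\iota-\partial h-h\partial$ preserves the augmentation and vanishes in degrees greater than $d-1$.
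\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Let $k>n/2$, and let $F$ be a finite set of $k$-simplices of $S_*(\G)$. Take $\Delta,\cH,f$ from Proposition~\ref{prop:push} with $d=\lfloor n/2\rfloor$. Fix a point $o$ that lies on no hyperplane of $\cP$. Let $K_*\subset S_*(\G)$ be spanned by the simplices $(\gamma_0,\dots,\gamma_i)$ for which $\gamma_0o,\dots,\gamma_io$ lie in a single chamber of $\cH$. This is a complex of free $\Q\Delta$-modules.

Since closed chambers are contractible, there is a $\Delta$-equivariant augmentation-preserving chain map $K_*\to C_*(\cH)$. There is also such a map $C_*(\HH^n;\Q)\to S_*(\G)$. Composing these with $f$ gives an equivariant augmentation-preserving chain map $K_*\to S_*(\G)$ that vanishes in degree $k$. As $S_*(\G)$ is a resolution of $\Q$, this map is homotopic to the inclusion by a $\Delta$-equivariant homotopy $H$. For $\sigma\in K_k$ we get $\sigma=\partial H\sigma+H\partial\sigma$, and hence $\partial H\partial\sigma=\partial\sigma$.

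Extend $H$ by zero to the remaining $(k-1)$-simplices, and let $\gamma\Delta$ be a uniformly random coset. Then $\gamma H\gamma^{-1}$ is an invariant random linear map. It satisfies the required equation at $(\gamma_0,\dots,\gamma_k)$ unless a hyperplane of $\gamma\cH$ separates two of the points $\gamma_io$. Only finitely many hyperplanes of $\cP$ do this for a simplex of $F$, say $L$ of them. So the probability of failure is at most $L\dens(\cH)$. The number $L$ does not depend on $\cH$, and the density can be taken arbitrarily small.
\end{proof}

\section{Measure equivalence classes}\label{sec:ME}

In this section $\G$ and $\Lambda$ are arbitrary countable groups. We say that $\Lambda$ \textbf{measure embeds} in $\G$ if the two groups have commuting free measure-preserving actions on a standard $\sigma$-finite measure space $\Omega$, each with a measurable fundamental domain, and the domain for $\G$ has finite positive measure.

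ME groups measure embed in each other. Also, a discrete subgroup of $\Isom(\HH^n)$ measure embeds in every hyperbolic lattice of dimension $n$. To see this, let the two groups act on $\Omega=\Isom(\HH^n)$ by left and right translations, which both preserve Haar measure.

\begin{proposition}\label{prop:transfer}
If $\Lambda$ measure embeds in $\G$ and $\G$ is compressible in degree $k$, then so is $\Lambda$.
\end{proposition}

\begin{proof}
Normalize the fundamental domain $\Omega_0$ of $\G$ to have measure one. The two fundamental domains determine a $\G$-equivariant map $p\colon\Omega\to\G$ and a $\Lambda$-equivariant map $r\colon\Omega\to\Lambda$. For $\omega\in\Omega$, define $p_\omega\colon\Lambda\to\G$ and $r_\omega\colon\G\to\Lambda$ by
\[
p_\omega(x)=p(x^{-1}\omega),\qquad r_\omega(y)=r(y^{-1}\omega).
\]
We use the same names for the induced chain maps. For $\gamma\in\G$ and $\lambda\in\Lambda$ we have
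\[
p_{\gamma\lambda\omega}=\gamma\circ p_\omega\circ\lambda^{-1},\qquad r_{\gamma\lambda\omega}=\lambda\circ r_\omega\circ\gamma^{-1}.
\]
Write $\theta=r_\omega p_\omega$. The prism operator
\[
E_\omega(x_0,\dots,x_i)=\sum_{j=0}^i(-1)^j(\theta x_0,\dots,\theta x_j,x_j,\dots,x_i)
\]
satisfies $\partial E_\omega+E_\omega\partial=\mathrm{id}-r_\omega p_\omega$ on $S_*(\Lambda)$.

Let $F$ be a finite set of $k$-simplices of $\Lambda$, let $\eps>0$, and choose $\omega\in\Omega_0$ at random. There is a finite set $F'$ of $k$-simplices of $\G$ with $\Prob(p_\omega\sigma\in F')\ge1-\eps/2$ for each $\sigma\in F$. Take $H$ as in Definition~\ref{def:compress} for $F'$ and $\eps/2$, independent of $\omega$, and set
\[
H'=r_\omega Hp_\omega+E_\omega.
\]
As a function of $(\omega,H)$, the map $H'$ is invariant under the diagonal action of $\G$. Its law is therefore the same whichever fundamental domain of $\G$ we use to sample $\omega$. Replacing $\Omega_0$ by $\lambda\Omega_0$ conjugates $H'$ by $\lambda$, so this law is $\Lambda$-invariant.

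For $\sigma\in F$, the equation $\partial H\partial p_\omega\sigma=\partial p_\omega\sigma$ holds with probability at least $1-\eps$. When it does,
\[
\partial H'\partial\sigma=r_\omega p_\omega\partial\sigma+\partial E_\omega\partial\sigma=\partial\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress} and Corollary~\ref{cor:betti}]
A discrete subgroup of $\Isom(\HH^n)$ measure embeds in the lattice of Fact~\ref{fact:special}. The theorem thus follows from Propositions~\ref{prop:lattice} and~\ref{prop:transfer}, and the corollary then follows from Proposition~\ref{prop:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ME}]
Lattices of the same dimension are ME by means of left and right translations. Conversely, suppose that $\G_n$ and $\G_m$ are ME hyperbolic lattices of dimensions $n<m$. By Fact~\ref{fact:betti}, both dimensions are odd. Put $k=(n+1)/2$.

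Let $\Lambda$ be a hyperbolic lattice of dimension $n+1$, regarded as a discrete subgroup of $\Isom(\HH^m)$. Then $\Lambda$ measure embeds in $\G_m$, which measure embeds in $\G_n$. By Theorem~\ref{thm:compress}, the group $\G_n$ is compressible in degree $k$. Applying Proposition~\ref{prop:transfer} twice shows that $\Lambda$ is too. But $\beta_k(\Lambda)\ne0$ by Fact~\ref{fact:betti}, which contradicts Proposition~\ref{prop:obstruction}.
\end{proof}

\end{document}
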